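\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{claim}{Claim}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ball}{ball}

\title{Independent transversals in locally sparse graphs:\\ the order of the error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a graph of maximum degree at most $d$ whose vertices are partitioned into blocks, so that no vertex has more than $m$ neighbors in any other block. Loh and Sudakov (2007) proved that blocks of size $d+o(d)$ force an independent transversal when $m=o(d)$, while Haxell and Wdowinski (2023) constructed examples with blocks of size roughly $d+2m$ and no independent transversal. We prove that blocks of size $d+km$ suffice for all $d\ge m\ge1$, where $k$ is an absolute constant. The error term is optimal up to the value of $k$. In particular, a graph is list colorable whenever the list sizes exceed the maximum color degree by an absolute constant. Thus the list coloring conjecture of Reed (1999), disproved by Bohman and Holzman (2002), holds up to an additive constant.
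\end{abstract}

\section{Introduction}

Throughout, $G$ is a finite graph and $\cP$ is a partition of $V(G)$ into \textit{blocks}. An \textit{independent transversal} (IT) is an independent set with exactly one vertex in each block. A basic question is how large the blocks must be, in terms of the degrees, to force an IT. Without further assumptions the answer is due to Haxell.

\begin{thm}[\cite{Ha}]\label{haxell}
If $G$ has maximum degree at most $d$, where $d\ge1$, and all blocks have size at least $2d$, then there is an IT.
\end{thm}

Szab\'o and Tardos \cite{SzTa} partitioned a disjoint union of copies of $K_{d,d}$ into blocks of size $2d-1$ with no IT, so Theorem \ref{haxell} is sharp. Smaller blocks suffice when neighborhoods are spread out. The \textit{local degree} is the largest number of neighbors that a vertex has in one block other than its own. For integers $d\ge m\ge1$, let $M(d,m)$ be the least integer such that blocks of at least this size force an IT whenever the maximum degree is at most $d$ and the local degree is at most $m$.

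Extending a list coloring theorem of Reed and Sudakov \cite{ReSu}, Loh and Sudakov \cite{LoSu} proved that $M(d,m)=d+o(d)$ when $m=o(d)$. For $m=1$ their error term is $d^{1-\epsilon}$ for some $\epsilon>0$. The asymptotic statement has since been extended to average degrees by Glock and Sudakov \cite{GlSu} and Kang and Kelly \cite{KaKe}, and to partitions into IT's by Zhang \cite{Zh}. To our knowledge, no error term smaller than a power of $d$ was known, even for $m=1$. In the other direction, Haxell and Wdowinski proved the following.

\begin{thm}[\cite{HaWd}]\label{lower}
If $m$ divides $d$, then $M(d,m)>d+2m-\left\lceil\frac{2m^2+m}{d+m}\right\rceil$.
\end{thm}

They posed the problem of determining $M(d,m)$. Our main result shows that the error term of their construction has the correct order, over the whole range of parameters.

\begin{thm}\label{main}
There is an absolute constant $k$ such that the following holds for all integers $d\ge m\ge1$. If $G$ has maximum degree at most $d$ and local degree at most $m$, and all blocks have size at least $d+km$, then there is an IT.
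\end{thm}

\begin{cor}\label{order}
For all integers $d\ge m\ge1$ we have $d+m\le M(d,m)\le d+km$.
\end{cor}

The case $m=1$ originates in list coloring. A list assignment $L$ has \textit{maximum color degree} at most $d$ if, for every vertex $x$, each color of $L(x)$ appears in the lists of at most $d$ neighbors of $x$. Reed \cite{Re} conjectured that lists of size $d+1$ then admit a proper coloring, and Bohman and Holzman \cite{BoHo} found counterexamples for every $d\ge2$. This left the question of whether $d$ plus a constant is enough (see \cite{BoHo,ReSu,HaWd}). The answer is yes.

\begin{cor}\label{list}
If a list assignment $L$ has maximum color degree at most $d$ and all lists have size at least $d+k$, then there is a proper $L$-coloring.
\end{cor}

Our constant $k$ is large, and we do not decide whether it can be taken to be $2$.

The difficulty in Theorem \ref{main} is that random choices perturb block sizes by much more than $km$. We therefore treat the nearly complete parts of $G$ by Hall's theorem, and use a random process only on the rest of $G$. Hall's condition tolerates errors in individual blocks, provided that their sum over any set of blocks is small compared with the size and the boundary of that set. Our key lemma (Lemma \ref{cuts}) reduces these exponentially many conditions to linear tests on which each choice has a small effect in Euclidean norm. Such tests can be met using the Lov\'asz local lemma and the recent solution of the Koml\'os conjecture by Guo, Fang, and Lu \cite{GuFaLu}. Selection in rounds goes back, for this problem, to \cite{ReSu,LoSu}. The separation into sparse and dense parts, and the savings from nonadjacent pairs, follow ideas of Reed \cite{Re0}.

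In Section \ref{section-consequences} we deduce the two corollaries. Section \ref{section-tools} develops the rounding tools, and Section \ref{section-two} uses them to handle graphs that are close to disjoint unions of cliques. Theorem \ref{main} is proved in Section \ref{section-proof}.

\section{Block sizes and list coloring}\label{section-consequences}

The lower bound in Corollary \ref{order} is the construction of \cite{HaWd}, with the divisibility assumption removed.

\begin{proof}[Proof of Corollary \ref{order}]
The upper bound is Theorem \ref{main}. For the lower bound, write $d=(r-1)m+b$ with $0\le b<m$, so that $r\ge2$. Begin with the Szab\'o--Tardos example. For each of its blocks $U$, add $r-1$ copies of the complete $r$-partite graph with parts of size $m$, and form $r$ new blocks, each containing one part of each copy. Deal the vertices of $U$ cyclically into these blocks, listing consecutively those on the same side of a $K_{d,d}$. The local degree is now at most $m$, since $\lceil d/r\rceil\le m$.

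The added copies can represent at most $r-1$ of the $r$ blocks. An IT would therefore meet every original block $U$, which is impossible. Finally, $2d-1-r(m+b-1)=(r-2)(m-b)+r-1\ge0$, so each new block has at least $(r-1)m+(m+b-1)=d+m-1$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
We may assume $d\ge1$. For each vertex $x$ form the block $\{(x,c):c\in L(x)\}$, and join $(x,c)$ to $(y,c)$ when $xy$ is an edge. This graph has maximum degree at most $d$ and local degree at most $1$. Its IT's are the proper $L$-colorings.
\end{proof}

The same argument gives the bound $d+k$ for correspondence colorings and for the cooperative colorings of \cite{AhHoHoSp}, since their auxiliary graphs also have local degree at most $1$. The following remains open.

\begin{prob}[\cite{AhHoHoSp,HaWd}]
Is $M(d,1)=d+2$ for every $d\ge2$?
\end{prob}

\section{Rounding tools}\label{section-tools}

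All index sets are finite. For a vector $x$ and a set $U$ we write $x(U)=\sum_{u\in U}x_u$. Open and closed neighborhoods are denoted by $N(v)$ and $N[v]$, and $z_+=\max\{z,0\}$. Implied constants are absolute unless we say otherwise.

\subsection{Rounding to an independent set}

We use the theorem of Guo, Fang, and Lu, with the constant from the elementary proof of Karingula and Lovett.

\begin{thm}[\cite{GuFaLu,KaLo}]\label{komlos}
For any finite family of real vectors $a_v$ with $\|a_v\|_2\le1$, there are signs such that $\|\sum_v\pm a_v\|_\infty\le36$.
\end{thm}

Suppose that all entries of $p\in[0,1]^V$ are multiples of $\eta=2^{-j}\le1/2$. A \textit{step at scale $\eta$} changes each odd multiple by $\pm\eta$. It makes all entries multiples of $2\eta$, keeps them in $[0,1]$, and does not enlarge the support. The first assertion below is the argument of Lov\'asz, Spencer, and Vesztergombi \cite{LoSpVe}.

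\begin{lem}\label{round}
There is a constant $C_0$ with the following property. Given $p\in[0,1]^V$ and vectors $a_v$ with $\|a_v\|_2\le1$, there is a set $Z\subseteq\supp p$ with
\[
\Big\|\sum_{v\in Z}a_v-\sum_{v\in V}p_va_v\Big\|_\infty\le C_0 .
\]
If a graph on $V$ satisfies $p(N[v])\le1/C_0$ for all $v\in\supp p$, then $Z$ can also be taken independent.
\end{lem}

\begin{proof}
Round $p$ down to a dyadic vector, with error at most $1$. Then take steps at increasing scales, with signs from Theorem \ref{komlos}. The step at scale $\eta$ has error at most $36\eta$, which proves the first assertion.

Next suppose only that $p(N[v])\le1$ on the support. Before the step at scale $\eta$, let $L\ge1$ bound $p(N[v])$ on the current support. Append to $a_v$ the indicator vector of $N[v]\cap\supp p$ multiplied by $\sqrt{\eta/L}$, which has norm at most $1$. The step then increases $L$ by $O(\sqrt{L\eta})$, and hence increases $\sqrt L$ by $O(\sqrt\eta)$. We end with a set $Y$ that has error $O(1)$ and induces a graph of maximum degree at most an absolute constant $D$.

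Split the edges of this graph into $2D$ matchings, and halve $Y$ once for each matching as follows. For every edge $uv$ of the matching with both ends still present, keep one end, according to a sign given to $a_u-a_v$. Keep or discard each other vertex $v$ according to a sign given to $a_v$. By Theorem \ref{komlos}, this halves the vector sum up to an error $O(1)$. The final set is independent, and its sum is within $O(1)$ of $4^{-D}\sum p_va_v$. Applying this to $4^Dp$ proves the second assertion.
\end{proof}

\subsection{Keeping many functions near their means}

The next lemma is a nonlinear version of a discrepancy bound of Harvey \cite{Har}.

\begin{lem}\label{lipschitz}
Let $f_i$ be functions of independent two-valued random variables, such that changing the variable $\omega$ changes $f_i$ by at most $b_i(\omega)$. Suppose that $\sum_\omega b_i(\omega)\le1$ for all $i$ and $\sum_ib_i(\omega)^2\le\nu^2$ for all $\omega$. Then some outcome satisfies $|f_i-\E f_i|=O(\nu^{1/4})$ for all $i$.
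\end{lem}

\begin{proof}
We may assume that $\nu$ is small. Put $\nu_j=2^{-j}\nu$, $\Omega_{i,j}=\{\omega:b_i(\omega)>\nu_{j+1}\}$, and $n_{ij}=|\Omega_{i,j}|$. Since $\Omega_{i,-1}$ is empty, $f_i-\E f_i$ is the sum over $j\ge0$ of
\[
D_{ij}=\E[f_i\mid\Omega_{i,j}]-\E[f_i\mid\Omega_{i,j-1}],
\]
and only finitely many terms are nonzero. Consider the bad events $|D_{ij}|>\nu^{1/4}\nu_jn_{ij}+\nu_j^{1/2}$. Given the variables in $\Omega_{i,j-1}$, the function $D_{ij}$ has mean zero and depends on at most $n_{ij}$ variables, each with effect at most $\nu_j$. By the bounded differences inequality \cite{Mc}, the bad event has probability at most
\[
x_j\exp(-2\nu^{1/2}n_{ij}),\qquad\text{where }x_j=2\exp(-\nu_j^{-1/4}).
\]
For fixed $j$, each variable lies in at most $4^{j+1}$ of the sets $\Omega_{i,j}$, and $\sum_j4^{j+1}x_j\le\nu^{1/2}$. Thus the general local lemma \cite{AlSp} applies with weights $x_j$, and some outcome avoids all bad events. The result follows because $\sum_j\nu_jn_{ij}\le4\sum_\omega b_i(\omega)\le4$.
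\end{proof}

We need a version for processes driven by a sparse random set. We obtain it by repeated halving, in the spirit of \cite{Al,LoSu}. Given a graph $\Gamma$ on $\Omega$ and a radius $r$, let $\ball(\omega,Z)$ be the set of elements within distance $r$ of $\omega$ in $\Gamma[Z\cup\{\omega\}]$.

\begin{lem}\label{transfer}
For all $R,r\ge1$ and $\tau>0$ there is $\nu>0$ such that the following holds. Let $p\in[0,1]^\Omega$ satisfy $p(N_\Gamma[\omega])\le R$ for all $\omega$, and let $\mathbf Z$ contain each $\omega$ independently with probability $p_\omega$. Suppose that functions $F_i:2^\Omega\to\mathbb R$ and nonnegative vectors $b_i$ satisfy
\[
|F_i(Z\cup\{\omega\})-F_i(Z\setminus\{\omega\})|\le b_i(\ball(\omega,Z)),\qquad
\sum_\omega p_\omega b_i(\omega)\le1,\qquad \sum_ib_i(\omega)^2\le\nu^2
\]
for all values of the free indices. Then some $Z$ satisfies $|F_i(Z)-\E F_i(\mathbf Z)|\le\tau$ for all $i$.
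\end{lem}

\begin{proof}
Here implied constants depend on $R$ and $r$, and we assume $\nu,\tau\le1$. Write $\widehat F_i(p)=\E F_i(\mathbf Z)$, a multilinear function of $p$. Round $p$ down to a dyadic vector, changing each $\widehat F_i$ by at most $\tau/3$. We now take steps at increasing scales, maintaining $\sum p_\omega b_i(\omega)\le2$ for all $i$ and $p(N_\Gamma[\omega])\le2R$ on the support.

Let $p'$ result from a step at scale $\eta$ with independent uniform signs. Always $p'\le2p$, so the sign at $\omega$ affects $\widehat F_i(p')$ by at most
\[
2\eta\sum 2^jp_{\omega_1}\cdots p_{\omega_j}\,b_i(\omega_j),
\]
where the sum is over paths $\omega=\omega_0,\ldots,\omega_j$ in $\Gamma$ with $0\le j\le r$. As a vector indexed by $i$, this has Euclidean norm $O(\eta)$. Its sum over $\omega\in\supp p$ is $O(1)$, as we see by using $\eta\le p_\omega$ and reversing the paths. The same two bounds hold for the functions $\sum p'_\omega b_i(\omega)$. They hold for the functions $p'(N_\Gamma[\omega])$, $\omega\in\supp p$, with $O(\sqrt\eta)$ in place of $O(\eta)$.

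By Lemma \ref{lipschitz}, some choice of signs changes all these functions by $O(\eta^{1/8})$. Hence we can continue, with total change at most $\tau/3$, until all entries are multiples of some $\eta_0=\eta_0(R,r,\tau)>0$. At that point $\Gamma[\supp p]$ has maximum degree at most $2R/\eta_0$, and $b_i(\supp p)\le2/\eta_0$. Lemma \ref{lipschitz}, applied directly to the functions $F_i(\mathbf Z)$ after rescaling, gives a last error of at most $\tau/3$ if $\nu$ is small enough.
\end{proof}

\subsection{Controlling all cuts}

A \textit{$\gamma$-network} on a set $\cN$ of nodes is a symmetric nonnegative matrix $P$ with entries at most $\gamma$ and row sums at most $1$. For $A\subseteq\cN$ put
\[
\partial(A)=\sum_{u\in A}\big(1-P(u,A)\big).
\]
The matrix in the following lemma plays the role of a congestion approximator, as in Sherman \cite{Sh}. What we need in addition is the Euclidean bound (i).

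\begin{lem}\label{cuts}
Let $P$ be a $\gamma$-network, let $2\le\kappa\le1/\gamma$, and let $a\in\mathbb R^{\cN}$ be nonnegative. There is a nonnegative matrix $T$ with $\|Ta\|_\infty\le1$ such that
\begin{itemize}
\item[(i)] $\|Tb\|_2=O(\kappa^{-1/2})$ whenever $\|b\|_1\le1$ and $\|b\|_\infty\le\gamma$; and
\item[(ii)] $|\xi(A)|\le O(\|T\xi\|_\infty)\big(\partial(A)+\kappa\gamma|A|+a(A)\big)$ for all $\xi\in\mathbb R^{\cN}$ and $A\subseteq\cN$.
\end{itemize}
\end{lem}

\begin{proof}
Take $\lceil1/\gamma\rceil+1$ copies of the network, and join distinct copies of $u$ with weight $(1-P(u,\cN))/\lceil1/\gamma\rceil$. This preserves $\partial$ on the first copy. Extending vectors by zero, we may thus assume that all row sums equal $1$, so that $\partial(A)$ is the weight between $A$ and its complement.

Let $\rho_i=2^{i-1}\kappa\gamma$, and let $t\ge1$ be least with $\rho_t\ge1/2$. Put $U_t=\cN$. For $1\le i<t$, choose $U_i$ to maximize
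\[
\sum_{v\in\cN}\min\{P(v,U),\rho_i\}-\frac{i}{i+1}|U|
\]
over $U\subseteq\cN$. Call $v$ \textit{$i$-served} if $P(v,U_i)\ge\rho_i/2$, and \textit{$i$-uncrowded} if $P(v,U_i)\le2\rho_i$. Since $\gamma\le\rho_i/2$, considering the addition or removal of one node $u$ gives
\begin{align*}
P(u,\{v:v\text{ is not $i$-served}\})&\le i/(i+1)&&\text{if }u\notin U_i,\\
P(u,\{v:v\text{ is $i$-uncrowded}\})&\ge i/(i+1)&&\text{if }u\in U_i.
\end{align*}
The second inequality also holds for $i=t$. Summing it over $U_1\cap A$ yields
\begin{equation}\label{top}
|U_1\cap A|\le2\partial(A)+4\kappa\gamma|A|.
\end{equation}
Moreover, if $D_i$ is the set of nodes that are both $i$-served and $(i+1)$-uncrowded, then $P(u,D_i)\ge\frac1{(i+1)(i+2)}$ for all $u\in U_{i+1}\setminus U_i$.

Define a linear map $\Pi_i$ that moves mass from $U_{i+1}$ to $U_i$ as follows. Mass on $U_{i+1}\cap U_i$ stays in place. Mass at $u\in U_{i+1}\setminus U_i$ is divided among the nodes $v\in D_i$ in proportion to $P(u,v)$. Each such $v$ then divides what it received among the nodes $u'\in U_i$ in proportion to $P(v,u')$. If all initial masses have absolute value at most $1$, then $u$ sends $O(i^2)P(u,v)$ to $v$. So $v$ receives $O(i^2\rho_i)$ in total, and sends $O(i^2)P(v,u')$ to $u'$. Therefore
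\begin{equation}\label{move}
|z(A)-(\Pi_iz)(A)|\le O(i^2)\|z\|_\infty\,\partial(A).
\end{equation}

For a vector $\xi$ put $\xi_t=\xi$, and obtain $\xi_i$ by setting the entries of $\xi_{i+1}$ on a set $H_{i+1}$ to zero and then applying $\Pi_i$. Here $H_i=\{u\in U_i:a_i(u)>i^{-4}\}$ is defined by running this recursion on $a$. Let $T\xi$ have coordinates
\[
\frac{\xi_i(u)}{\max\{a_i(u),i^{-4}\}}\qquad(1\le i\le t,\ u\in U_i).
\]
Then $T$ is nonnegative and $\|Ta\|_\infty\le1$.

For (i), we have $\|b_i\|_1\le1$ and $\|b_i\|_\infty\le\|b_{i+1}\|_\infty+2\gamma/\rho_i$. By induction $\|b_i\|_\infty\le4\gamma/\rho_i$, so $\|Tb\|_2^2\le\sum_i4i^8\gamma/\rho_i=O(1/\kappa)$.

For (ii), we may assume $\|T\xi\|_\infty\le1$. Then $|\xi_i|\le i^{-4}$ outside $H_i$, so \eqref{top} and \eqref{move} give
\[
\xi(A)=\sum_i\xi_i(A\cap H_i)+O\big(\partial(A)+\kappa\gamma|A|\big).
\]
The same holds with $a$ in place of $\xi$. Since $|\xi_i|\le a_i$ on $H_i$, this proves (ii).
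\end{proof}

\section{Independent transversals with a second partition}\label{section-two}

Let $\cP$ and $\cK$ be partitions of a set $V$. We view a vertex in $B\cap K$, where $B\in\cP$ and $K\in\cK$, as an edge between the nodes $B$ and $K$. For $I\subseteq\cP$ and $J\subseteq\cK$, let $V_I$ and $V_J$ be the corresponding unions. Given demands $q_B\ge0$ and capacities $h_v\in[0,\infty]$, the max-flow min-cut theorem provides $0\le y\le h$ with all $y(B)=q_B$ and all $y(K)\le1$, as long as
\begin{equation}\label{flow}
q(I)\le|J|+h(V_I\setminus V_J)\qquad\text{for all }I,J.
\end{equation}
In our application of the next theorem, the members of $\cK$ will be the nearly complete parts of $G$, and $H$ will consist of the edges between them.

\begin{thm}\label{two}
There are constants $\varepsilon_0,k_0>0$ with the following property. Let $H$ be a graph with vertex partitions $\cP,\cK$ and positive vertex weights $x$. Put $\ell(v)=x(N_H(v))$, and let $0<\gamma\le\varepsilon_0$. Suppose that for all $B\in\cP$, $K\in\cK$, and $v\in V(H)$,
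\[
x(B\cap K)\le\gamma,\qquad x(K)\le1,\qquad\ell(v)\le\varepsilon_0,\qquad
x(B)\ge1+k_0\gamma+\frac1{20}\sum_{u\in B}x_u\ell(u).
\]
Then $H$ has an IT with respect to $\cP$ that contains at most one vertex of each $K\in\cK$.
\end{thm}

\begin{proof}
Let $\lambda>0$ be a sufficiently small constant, on which the implied constants will not depend. Put $\kappa=1/\lambda$, $\varepsilon_0=\lambda^2$, and $k_0=3\kappa$. Scaling each block of weight more than $2$ down to weight $2$ preserves the hypotheses. So we may write $x(B)=1+\sigma_B$ with $\sigma_B\le1$.

Call a pair $(I,J)$ \textit{tight} if $|J|\le x(V_I)$. For a tight pair write
\[
A=I\cup J,\qquad X=V_I\setminus V_J,\qquad\Theta=x(X)+\sigma(I).
\]
In the bipartite $\gamma$-network given by $P(B,K)=x(B\cap K)/x(B)$, we have $\partial(A)\le|J|-|I|+2x(X)$ and $|A|\le3|I|$. Hence $\partial(A)+\kappa\gamma|A|\le2\Theta$. Take $T$ from Lemma \ref{cuts} with $a=0$, and put $T'\xi=(\xi,TP\xi)$. Since $|\xi(A)-(P\xi)(A)|\le2\|\xi\|_\infty\partial(A)$, we obtain
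\begin{equation}\label{Tprime}
\|T'b\|_2\le\|b\|_2+O(\sqrt\lambda)\|b\|_1,\qquad|\xi(A)|\le O(\|T'\xi\|_\infty)\,\Theta .
\end{equation}

For a vertex weighting $f$, define
\[
\Phi(f)=f(V_I)-f(V_J),\qquad\Psi(f)=\sum_vf_v\,x(N_H(v)\cap V_I).
\]
Note that $\Psi(x)\le20\sigma(I)$, and that $\Phi(f)\le0$ if $f\ge0$ vanishes on $X$. For $v\in B\cap K$, let $D_v$ be the node vector with $1$ at $B$ and $-1$ at $K$. Let $E_v$ have entry $x(N_H(v)\cap B')$ at each $B'\in\cP$. All other entries are zero. Then $\Phi(f)$ and $\Psi(f)$ are the sums over $A$ of $\sum f_vD_v$ and $\sum f_vE_v$.

Suppose that $0\le f\le\mu$ and that $\ell\le\eta$ on $\supp f$. To \textit{round $f$ with unit $\mu$} is to apply Lemma \ref{round} to $f/\mu$ and the vectors $(T'D_v,T'E_v/\eta)$, which have norm $O(1)$. This gives a set $Z$ such that $g=\mu1_Z-f$ satisfies
\begin{equation}\label{errors}
|g(B)|,|g(K)|=O(\mu),\qquad|\Phi(g)|=O(\mu)\Theta,\qquad|\Psi(g)|=O(\mu\eta)\Theta
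\end{equation}
for all nodes and all tight pairs.

Put $\beta_i=8^{-i}\lambda^{5/4}$. We will construct independent sets $Z_1\subseteq Z_2\subseteq\cdots$ such that every tight pair satisfies:
\begin{itemize}
\item[(a)] $\Psi(1_{Z_i})\le40i\,\sigma(I)/\lambda+(\frac12-2^{-i-1})\Theta$;
\item[(b)] if $Z_i\cap X=\emptyset$, then $|I|+2^{1-i}\sigma(I)-|J|\le\beta_i\Theta$.
\end{itemize}

\textit{The first set.} We round three times, always with $\eta=\lambda$. First round $x$ with unit $\lambda^{3/2}$ to a set $Y$ that is independent in $H$ and meets each $B\cap K$ at most once. Lemma \ref{round} allows this because $(\varepsilon_0+\gamma)/\lambda^{3/2}\le1/C_0$. Next round $f=\lambda^{3/2}1_Y$ with unit $\lambda$ to a set $Y'\subseteq Y$.

Call a node \textit{light} if its $x$-weight is less than $1/2$. All light nodes are in $\cK$. By \eqref{errors}, every other node is incident with at least $1/(4\lambda)$ edges of $Y'$, and these lead to distinct nodes. Let $Q$ be the linear map that discards the mass at light nodes and divides the mass at each other node equally among its $Y'$-neighbors. By \eqref{Tprime}, $\|T'QD_v\|_2=O(\sqrt\lambda)$. Round $f$ again with unit $\lambda$, now appending the vectors $\lambda^{-1/2}T'QD_v$, to obtain $Y''\subseteq Y$. Then $\xi=\sum_v(\lambda1_{Y''}-f)_vD_v$ satisfies
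\[
\|\xi\|_\infty=O(\lambda),\qquad|(Q\xi)(A)|=O(\lambda^{3/2})\Theta .
\]
Let $Z_1=Y'\cup Y''$. Property (a) follows from \eqref{errors}.

For (b), suppose $Z_1\cap X=\emptyset$. By tightness, $\Phi(x)\ge\sum_{K\in J}(1-x(K))\ge j/2$, where $j$ is the number of light nodes in $J$. The number $e$ of edges of $Y'$ with exactly one end in $A$ satisfies
\[
\lambda e=-\Phi(\lambda1_{Y'})\le O(\lambda)\Theta-\Phi(x)\le O(\lambda)\Theta .
\]
Consequently $|\xi(A)-(Q\xi)(A)|\le\|\xi\|_\infty(8\lambda e+j)\le O(\lambda^2)\Theta+O(\lambda)\Phi(x)$, and so
\[
0\ge\Phi(\lambda1_{Y''})=\Phi(f)+\xi(A)\ge(1-O(\lambda))\Phi(x)-O(\lambda^{3/2})\Theta .
\]
This gives (b), because $|I|+\sigma(I)-|J|\le\Phi(x)$.

\textit{The later sets.} Given $Z_i$, let $W_i$ be the set of vertices $v$ with $\ell(v)\le2^{-i}\lambda$ and no neighbor in $Z_i$. By (a),
\[
x(V_I\setminus W_i)\le20\cdot2^i\sigma(I)/\lambda+\Psi(1_{Z_i})\le40\cdot2^i\sigma(I)/\lambda+\Theta/2 .
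\]
Hence $\Theta\le2x(X\cap W_i)+82\cdot2^i\sigma(I)/\lambda$. If $Z_i\cap X=\emptyset$, then (b) now gives
\[
|I|+2^{-i}\sigma(I)\le|J|+2\beta_i\,x(X\cap W_i).
\]
Thus \eqref{flow} holds for the demands $1+2^{-i}\sigma_B$, with capacities $\infty$ on $Z_i$, $2\beta_ix_v$ on $W_i\setminus Z_i$, and $0$ elsewhere. (For pairs that are not tight it holds trivially.) Let $y$ be the resulting weighting, and let $f\le x$ be the restriction of $y/(2\beta_i)$ to $W_i\setminus Z_i$.

Round $f$ with unit $\lambda$ and $\eta=2^{-i}\lambda$ to an independent set $Z$, and put $Z_{i+1}=Z_i\cup Z$. By \eqref{errors}, $\Psi(1_Z)\le20\sigma(I)/\lambda+O(2^{-i}\lambda)\Theta$, which gives (a). If $Z_{i+1}\cap X=\emptyset$, then
\[
|I|+2^{-i}\sigma(I)-|J|\le\Phi(y)\le2\beta_i\Phi(f)\le2\beta_i\,O(\lambda)\Theta\le\beta_{i+1}\Theta,
\]
which is (b).

For large $i$, the set $W_i$ contains only isolated vertices of $H$. Then $y$ has independent support, and $y(B)\ge1\ge y(K)$ for all $B$ and $K$. Hall's theorem gives the required IT inside this support.
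\end{proof}

\section{Proof of Theorem \ref{main}}\label{section-proof}

Choose constants
\[
0<1/k\ll1/\kappa\ll\tau\ll\delta\ll\varepsilon\ll\varepsilon_0,
\]
each sufficiently small in terms of those to its right, with $k$ an integer. \textit{In this section implied constants may depend on $\varepsilon$ and $\delta$, but not on $\tau$, $\kappa$, or $k$.}

By Theorem \ref{haxell} we may assume $km<d$. Deleting edges and vertices, we may also assume that each block is independent and has size exactly $d+km$. Put $n=d+m$ and $\gamma=m/n<1/k$, and write $\sz U=|U|/n$. Then $\sz B=1+(k-1)\gamma\le2$ for each block $B$. The block containing $v$ is $B(v)$.

\subsection{The cores}

A \textit{free pair} consists of two nonadjacent vertices in different blocks. A set is \textit{complete} if it meets at least two blocks and contains no free pair. A complete set $K$ has at most $m$ vertices in each block. So each of its vertices has at most $n-|K|$ neighbors outside $K$, and in particular $|K|\le n$. Given weights $\pi$ on free pairs, let $\pi[v]$ be the total weight of the pairs contained in $N(v)$. Put $\zeta=\varepsilon/40$.

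\begin{claim}\label{cores}
There are a family $\cK$ of disjoint complete sets of size at least $(1-3\varepsilon)n$, and nonnegative weights $\pi$ on the free pairs in $S=V(G)\setminus\bigcup\cK$, such that:
\begin{itemize}
\item[(a)] the pairs containing any given vertex have total weight at most $2/n$;
\item[(b)] for each $K\in\cK$ there is $S_K\subseteq S$ with $\sum_{v\in K}\pi[v]\ge|S_K|/5$, such that each vertex of $S\setminus S_K$ has at least $n/20$ non-neighbors in $K$;
\item[(c)] for each $v\in S$, either $\sz{N(v)\cap S}\le1-\zeta$, or $N(v)\cap S$ contains at least $\zeta n^2$ free pairs, or $\pi[v]\ge\zeta$.
\end{itemize}
\end{claim}

\begin{proof}
Repeatedly choose a largest complete set $K^*$ disjoint from the earlier ones, as long as its size is at least $(1-\varepsilon)n$. For such a set, let $Y$ consist of the outside vertices with at least $0.9n$ neighbors in $K^*$. Then $|Y|\le2\varepsilon n$, and $Y$ meets none of the chosen sets. Take a maximal matching $M$ of free pairs in $K^*\cup Y$. Each pair meets $Y$, and the unmatched vertices form a complete set, so $|Y|/2\le|M|\le|Y|$.

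Put $K=K^*\setminus V(M)$ into $\cK$, set $S_K=Y\cup V(M)$, and give weight $1/n$ to each pair of $M$. Every vertex of $S_K$ has at least $0.8n$ neighbors in $K$, so every pair of $M$ has at least $0.6n$ common neighbors there. Since $|S_K|\le3|M|$, this gives (b). Also, $S$ contains no complete set of size at least $(1-\varepsilon)n$. Such a set would avoid every $S_K$ by the degree bound, and so the choice of sets would have continued.

Next, for each vertex $u$, take a maximal matching $M_u$ of free pairs in $N(u)\cap S$, and add $1/n^2$ to the weight of each of its pairs. Then (a) holds.

For (c), suppose that the first two alternatives fail for $U=N(v)\cap S$. At least $n/3$ vertices $u\in U$ lie in at most $4\zeta n$ free pairs of $U$. Each such $u$ has at least $(1-6\zeta)n$ neighbors in $U$, and hence at most $6\zeta n$ outside. Fewer than $(1-\varepsilon)n$ vertices of $N(u)\cap S$ are unmatched by $M_u$, so at least $(\varepsilon/2-9\zeta)n\ge\varepsilon n/4$ pairs of $M_u$ lie in $U$. Thus $\pi[v]\ge\varepsilon/12\ge\zeta$.
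\end{proof}

We call the members of $\cK$ \textit{cores}, and write $K(v)$ for the core containing $v\notin S$. Define
\[
s_B=\sz{B\cap S},\qquad\eta_K=1-\sz K,\qquad\ell(v)=\sz{N(v)\cap S},\qquad\ell'(v)=\eta_{K(v)}-\ell(v),
\]
the last only for $v\notin S$. A core vertex $v$ has at most $\ell'(v)n$ neighbors in other cores.

\subsection{A random partial transversal}

Put $c=\zeta/10^5$, $\theta=c/1600$, and $r_t=(1-\theta)^t$. Let $t^*$ be least with $r_{t^*}\le\delta^3$. We select vertices of $S$ in rounds $0,1,\ldots,t^*$. The set $\Omega$ of \textit{candidates} contains one copy of each vertex of $S$ for each round, and also the free pairs of $S$, which belong to round $0$. Two candidates \textit{conflict} if they meet a common block or contain adjacent vertices. Let $\Gamma$ be the conflict graph, and order the candidates within each round.

Each candidate $\omega$ is \textit{active} independently with probability $p_\omega\le\bar p_\omega$. Here $\bar p_\omega=1/(100n)$ for a vertex and $\bar p_\omega=\pi_\omega/100$ for a pair. In round $0$ we take $p_\omega=\bar p_\omega$, and the other probabilities will be fixed in Claim \ref{marginals}. An active candidate is \textit{selected} unless it conflicts with a selected candidate of an earlier round, or with an earlier active candidate of its own round. The selected vertices form an independent set with at most one vertex in each block.

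We have $\bar p(N_\Gamma[\omega])=O(1)$. If $Z$ is the active set, then changing the activity of $\omega$ affects the selection only of candidates in $\ball(\omega,Z)$, with radius $t^*+1$.

Let $u_B$ be the indicator that $B$ is \textit{unfilled}, meaning that it has no selected vertex. Let $\alpha_v$ be the indicator that $v$ is \textit{alive}, meaning that it has no selected neighbor. Their means are $\bar u_B$ and $\bar\alpha_v$. These refer to the end of the process, and an argument $(t)$ refers to the end of round $t$.

\begin{claim}\label{covariance}
There are nonnegative numbers $\iota(v,B)$ and $\iota(B',B)$, depending on $\bar p$ but not on $p$, such that at the end of any round
\[
|\mathrm{Cov}(\alpha_v,u_B)|\le\iota(v,B),\quad
|\mathrm{Cov}(\alpha_v\alpha_{v'},u_B)|\le\iota(v,B)+\iota(v',B),\quad
|\mathrm{Cov}(u_{B'},u_B)|\le\iota(B',B).
\]
Writing $\iota_v=\iota(v,B(v))$, they satisfy
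\[
\sum_B\iota(v,B)=O(1),\qquad\sum_B\iota(B',B)=O(1),\qquad\frac1n\sum_{v\in B}\iota_v=O(\gamma).
\]
\end{claim}

\begin{proof}
Let $Z^+$ contain each $\omega$ independently with probability $2\bar p_\omega$. For $X,Y\subseteq\Omega$ put
\[
\iota(X,Y)=\E\sum_{\omega\in Z^+}|\ball(\omega,Z^+)\cap X|\cdot|\ball(\omega,Z^+)\cap Y| .
\]
Suppose that indicators $f$ and $g$ are determined by the selected candidates in $X$ and in $Y$, respectively. Let $Z,Z'$ be independent copies of the active set. In the identity $\mathrm{Cov}(f,g)=\E[f(Z)(g(Z)-g(Z'))]$, pass from $Z$ to $Z'$ one coordinate at a time. The term for $\omega$ is $p_\omega(1-p_\omega)$ times the expected product of two differences: the effect of $\omega$ on $f$ at $Z$, and its effect on $g$ at an intermediate set. Couple so that $Z\cup Z'\subseteq Z^+$. The product vanishes unless $\ball(\omega,Z^+)$ meets both $X$ and $Y$. Hence $|\mathrm{Cov}(f,g)|\le\iota(X,Y)$.

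The size of a ball of radius $2(t^*+1)$ in $Z^+$ has second moment $O(1)$, by comparison with a branching process whose offspring have bounded first and second moments. So $\iota(X,\Omega)=O(\bar p(X))$. Now represent $v$ by the candidates meeting $N(v)$, and $B$ by the candidates meeting $B$. These sets have $\bar p$-weight $O(1)$. A candidate meets at most two blocks, and meets $N(v)$ for at most $2m$ vertices $v$ of any one block. The three bounds follow.
\end{proof}

In particular, at the end of any round,
\begin{equation}\label{variance}
\mathrm{Var}\Big(\sum_Bz_Bu_B\Big)=O(\gamma)\qquad\text{if }0\le z_B=O(\gamma)\text{ and }\sum_Bz_B=O(1).
\end{equation}

For $v\in S$ define the target $\mu_v=\frac1n\min\{1+\delta^2,1/s_{B(v)}\}\ge\frac1{2n}$. Let $\mu^0_v\le3/(100n)$ be the probability that $v$ is selected in round $0$. Call $v\in S$ \textit{good} if $\iota_v\le cr_{t^*}/4$. By Claim \ref{covariance}, all but $O(\gamma n)$ vertices of each $B\cap S$ are good.

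\begin{claim}\label{marginals}
We can choose the probabilities $p_{v,t}$ for rounds $t\ge1$ so that
\begin{equation}\label{target}
\Prb(v\text{ is selected by the end of round }t)\le\mu_v-r_t(\mu_v-\mu_v^0)
\end{equation}
for all $v\in S$ and $t\ge0$, with equality for good $v$. Moreover, for $v\in S\cap B$,
\[
\bar\alpha_v(t)\ge c,\qquad\bar u_B(t)\ge r_t/2,\qquad p_{v,t+1}\le\frac{r_t}{200n\,\bar u_B(t)} .
\]
\end{claim}

\begin{proof}
Statement \eqref{target} holds for $t=0$. Assume it for some $t$. Since $\mu(B\cap S)\le1$, it gives $\bar u_B(t)\ge r_t/2$. If $\chi_v$ counts the selected neighbors of $v$, it also gives
\[
\bar\alpha_v(t)=1-\E\chi_v+\E(\chi_v-1)_+\ge1-(1+\delta^2)\ell(v)+\E(\chi_v-1)_+ .
\]
Each pair candidate $\omega$ is selected with probability at least $\pi_\omega/200$. Hence every vertex $v$ of $G$ satisfies
\begin{equation}\label{pairgain}
\E(\chi_v-1)_+\ge\pi[v]/200 .
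\end{equation}
For a free pair in $N(v)\cap S$, consider also the event that its two vertices are active as single candidates in round $0$, while no other round $0$ candidate that conflicts with them or meets $N(v)$ is active. These events are disjoint, each has probability at least $\frac12(100n)^{-2}$, and each implies $\chi_v\ge2$. So all three cases of Claim \ref{cores}(c) give $\bar\alpha_v(t)\ge c$ for $v\in S$.

Now let $t<t^*$, and choose the probabilities for round $t+1$ in order. Take $p_{v,t+1}=0$ if $v$ is not good. If $v\in B$ is good, then after round $t$ it is alive and in an unfilled block with probability at least $c\bar u_B(t)-\iota_v\ge c\bar u_B(t)/2$. Independently, with probability at least $1/2$, no earlier conflicting candidate of round $t+1$ is active. The required increase in \eqref{target} is at most $2\theta r_t/n$. It is therefore attained exactly by some
\[
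p_{v,t+1}\le\frac{8\theta r_t}{cn\,\bar u_B(t)}=\frac{r_t}{200n\,\bar u_B(t)}\le\frac1{100n}.\qedhere
\]
\end{proof}

Call $B$ \textit{saturated} if $(1+\delta^2)s_B\ge1$. By Claim \ref{marginals}, every block has $\bar u_B\ge\delta^3/4$, and
\begin{equation}\label{unfilled}
\bar u_B\le\begin{cases}2\delta^3&\text{if $B$ is saturated,}\\ 1-s_B-\delta^2s_B/2+O(\gamma)&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Weights on the cores}

A core that loses only some of its vertices can still represent a block. We use this to show that the process costs the cores less than the union bound suggests. For $v\in K\in\cK$ put
\[
g_v=\mu(N(v)\cap S)-(1-\bar\alpha_v),\qquad\beta_v=\frac1n\sum_{v'\in K}\Prb(\alpha_v=1,\ \alpha_{v'}=0).
\]
Note that $g_v$ is the sum of the nonnegative terms $\mu(N(v)\cap S)-\E\chi_v$ and $\E(\chi_v-1)_+$. Each of $g_v$, $\beta_v$, and $1-\bar\alpha_v$ is at most $4\varepsilon$.

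\begin{claim}\label{saving}
Every core $K$ satisfies $\displaystyle\frac1n\sum_{v\in K}(g_v+\beta_v)\ge\frac{\delta^{3/2}}n\sum_{v\in K}\ell(v)-O(\gamma)$.
\end{claim}

\begin{proof}
Let $t_1$ be least with $r_{t_1}\le\delta$, and call the rounds after $t_1$ \textit{late}. For $U\subseteq S$ put
\[
\Lambda(U)=\sum_{w\in U}u_{B(w)}(t_1)\sum_{t>t_1}p_{w,t}.
\]
Given the history through round $t_1$, this bounds the probability that some vertex of $U$ in a then unfilled block is active late. For $t>t_1$ we have $\bar u_B(t_1)\le\bar u_B(t-1)+\delta$, so Claim \ref{marginals} gives $\bar u_{B(w)}(t_1)p_{w,t}\le\delta/n$. Since $t^*\le4\theta^{-1}\log(1/\delta)$, it follows that $\E\Lambda(U)\le\delta^{3/4}\sz U$.

Fix $v,v'\in K$, and let $U=(N(v')\cap S)\setminus N(v)$ and $D=\Prb(\alpha_v\ne\alpha_{v'})$. Let $\mathcal E$ be the event that $v'$ is alive after round $t_1$ and some vertex of $U$ is selected late. The number of late selections in $U$ is at most $(\chi_{v'}-1)_++1_{\mathcal E}$. By \eqref{target}, each $w\in U$ is selected by round $t_1$ with probability at most $\mu_w-\delta/(5n)$. Therefore
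\[
\delta\sz U/5\le g_{v'}+\Prb(\mathcal E).
\]

By \eqref{variance} and Chebyshev's inequality, except with probability $O(\gamma)$ both $\Lambda(N(v)\cap S)$ and $\Lambda(N(v')\cap S)$ are at most $\delta^{1/2}$. Consider only such histories. If $v'$ is alive after round $t_1$ and $v$ is not, then $v'$ stays alive with conditional probability at least $1/2$. These histories thus have probability at most $2D$. If both are alive, then $\mathcal E$ implies either that $\alpha_v\ne\alpha_{v'}$, or that there are late selections in both of the disjoint sets $U$ and $N(v)$. By independence of the activations, the latter contributes at most $\delta^{1/2}\E\Lambda(U)\le\delta^{5/4}\sz U$. Altogether,
\[
g_{v'}+3D\ge\delta\sz U/6-O(\gamma).
\]
Sum this over $v,v'\in K$, divide by $n^2$, and use Claim \ref{cores}(b). We get
\[
\frac1n\sum_{v\in K}(g_v+6\beta_v)\ge\frac\delta{120n}\sum_{v\in K}\sz{N(v)\cap(S\setminus S_K)}-O(\gamma).
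\]
Finally, \eqref{pairgain} and Claim \ref{cores}(b) give $\sum_{v\in K}g_v\ge|S_K|/1000\ge\frac1{1000}\sum_{v\in K}\sz{N(v)\cap S_K}$. The claim follows from these two inequalities.
\end{proof}

For $v\in B\cap K$ define the numbers
\[
z^\circ_v=1-\frac{\beta_v}2+\frac{\ell'(v)}2+\delta^2\ell(v),\qquad
z_v=\frac{z^\circ_v}{1+4\iota_v/\bar u_B},\qquad h_v=\frac3{n\bar u_B},
\]
and the random variables
\[
\tilde y_v=\frac{z_v\alpha_v}{n\bar\alpha_v\bar u_B},\qquad
W_K=\sum_{v'\in K}u_{B(v')}\tilde y_{v'},\qquad y_v=\tilde y_v(2-W_K)_+ .
\]
Since $W(2-W)\le1$, every outcome satisfies
\begin{equation}\label{capacity}
\sum_{v\in K}u_{B(v)}y_v\le1,\qquad0\le y_v\le\tfrac56h_v\alpha_v .
\end{equation}

\begin{claim}\label{mean}
For $v\in B\cap K$ we have $n\bar u_B\,\E y_v\ge1+\ell'(v)/2+\delta^2\ell(v)+\delta^2\eta_K-O(\gamma+\iota_v)$.
\end{claim}

\begin{proof}
The left side is at least $z_v(2-\E[W_K\mid\alpha_v=1])$. Let $v'\in B'\cap K$, and put $t=1/\bar\alpha_{v'}-\Prb(\alpha_v=1,\alpha_{v'}=0)$. Then $t\ge1/2$ and $\E[\alpha_v\alpha_{v'}]\le t\bar\alpha_v\bar\alpha_{v'}$. By Claim \ref{covariance},
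\[
n\,\E[u_{B'}\tilde y_{v'}\mid\alpha_v=1]\le z_{v'}\Big(t+\frac{2\iota_{v'}+2\iota(v,B')}{\bar u_{B'}}\Big)\le z^\circ_{v'}t+O(\iota(v,B')).
\]
As $K$ has at most $m$ vertices in each block, summing gives
\[
\E[W_K\mid\alpha_v=1]\le\frac1n\sum_{w\in K}\frac{z^\circ_w}{\bar\alpha_w}-0.9\beta_v+O(\gamma).
\]
For $w\in K$ we have $\bar\alpha_w\ge\sz K+\ell'(w)+g_w-\delta^2\ell(w)$, and hence
\[
\sz K\,z^\circ_w/\bar\alpha_w\le1-0.4\big(\beta_w+g_w+\ell'(w)\big)+3\delta^2\ell(w).
\]
Average this over $K$, using Claim \ref{saving} and $\ell+\ell'=\eta_K$. It follows that
\[
\E[W_K\mid\alpha_v=1]\le1-2\delta^2\eta_K-0.9\beta_v+O(\gamma).
\]
Since $z^\circ_v\ge0.9$ and $z_v=z^\circ_v-O(\iota_v)$, this proves the claim.
\end{proof}

\subsection{Fixing an outcome}

We will need to control the conflicts that remain after the process. For core vertices $v$ put
\[
L_v=\sum_{v'\in N(v)\setminus(S\cup K(v))}u_{B(v')}h_{v'},\qquad\psi_v=\Big(\frac{L_v}{10\varepsilon}-1\Big)_+ ,
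\]
and for all vertices $v$ put
\[
R_v=\delta^{-1/2}\sz{\{w\in N(v)\cap S:B(w)\text{ is saturated and unfilled}\}} .
\]
Then $\E L_v\le3\ell'(v)\le9\varepsilon$, so $\E\psi_v=O(\gamma)$ by \eqref{variance}. By \eqref{unfilled}, $\E R_v\le2\delta^{5/2}\ell(v)$. For unsaturated $B$ define
\[
F_B=\sum_{v\in B\setminus S}\Big(y_v-h_v\Big(\frac{L_v}{20}+\psi_v+R_v\Big)\Big),\qquad
F'_B=\sum_{v\in B\setminus S}h_v(1-\alpha_v+L_v+\psi_v+R_v),
\]
and for saturated $B$ define $F''_B=\frac1n\sum_{v\in B\cap S}(\alpha_v-R_v/\delta)$. Also put
\[
e_B=\frac1n\sum_{v\in B\setminus S}\eta_{K(v)},\qquad\sigma_B=s_B+e_B+k\gamma .
\]
Claims \ref{covariance} and \ref{mean} give $\bar u_B\E F_B\ge1-s_B+(k-1)\gamma+\delta^2e_B-O(\gamma)$. Together with \eqref{unfilled} and Claim \ref{marginals}, the estimates above yield
\begin{equation}\label{expectations}
\E F_B\ge1+\delta^2\sigma_B/2,\qquad\E F'_B=O(\sigma_B),\qquad\E F''_B\ge0.9c .
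\end{equation}

Consider the bipartite $\gamma$-network on $\cP\cup\cK$ given by $P(B,K)=|B\cap K|/|B|$. Apply Lemma \ref{cuts} to the vector $a$ that vanishes on $\cK$ and has
\[
a_B=e_B+\frac1n\sum_{v\in B\setminus S}s_{K(v)},\qquad\text{where }s_K=\frac1n\sum_{v\in K}s_{B(v)}\le2 .
\]
Let $T$ be the resulting matrix, and write $\Theta(A)=\partial(A)+\kappa\gamma|A|+a(A)$. Extend $F$ and $F'$ by zero to all nodes.

\begin{claim}\label{outcome}
There is an outcome in which $F''_B\ge c/2$ for every saturated $B$, and
\[
|F(A)-\E F(A)|\le\tau\Theta(A),\qquad|F'(A)-\E F'(A)|\le\tau\Theta(A)\qquad\text{for all }A\subseteq\cP\cup\cK.
\]
\end{claim}

\begin{proof}
Regard $F,F',F''$ as functions of an arbitrary set of selected vertices. Adding $w\in S$ to this set changes $F_B$ and $F'_B$ by $O(b_B(w))$, where
\[
b_B(w)=\frac1n\sum_{v\in B\setminus S}\Big(1_{v\in N(w)}+\sz{K(v)\cap N(w)}+\sz{K(v)\cap B(w)}+\sz{(N(v)\setminus K(v))\cap B(w)}\Big).
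\]
It changes $F''_B$ by $O(b''_B(w))$, where $b''_B(w)=\frac1n\sum_{v\in B}\big(1_{v\in N(w)}+\sz{N(v)\cap B(w)}\big)$. The degree bounds and $|B\cap K|\le m$ show that the vectors $b(w)$ and $b''(w)$ have entries $O(\gamma)$ and sum $O(1)$. Hence
\[
\|Tb(w)\|_2=O(\kappa^{-1/2}),\qquad\|b''(w)\|_2=O(\sqrt\gamma).
\]
A vertex of $K$ has at most $\eta_Kn$ neighbors outside $K$, so $\frac1n\sum_{w\in S}b_B(w)\le4a_B$. Also $\frac1n\sum_{w\in S}b''_B(w)=O(1)$. Recall that $T$ is nonnegative with $\|Ta\|_\infty\le1$, and that the candidates containing any one vertex have total probability $O(1/n)$.

After division by a constant, the coordinates of $TF$, $TF'$, and $F''$ therefore satisfy the hypotheses of Lemma \ref{transfer}, with $R,r=O(1)$ and $\nu=O(\kappa^{-1/2})$. Since $1/\kappa\ll\tau$, some outcome keeps them all within $\tau^2$ of their means. Now apply Lemma \ref{cuts}(ii) and \eqref{expectations}.
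\end{proof}

Fix this outcome. From now on, $V_I$ denotes the set of \textit{core} vertices in the blocks of $I\subseteq\cP$.

\begin{claim}\label{saturated}
There is an independent set $Z'\subseteq S$ of alive vertices that meets every unfilled saturated block and satisfies
\[
h(V_I\cap N(Z'))\le\sum_{v\in V_I}h_vR_v+\tau\Theta(I\cup J)\qquad\text{for all }I\subseteq\cP,\ J\subseteq\cK .
\]
\end{claim}

\begin{proof}
Give weight $\delta^{-1/2}/n$ to each alive vertex $w\in S$ that has $R_w\le\delta$ and lies in an unfilled saturated block. Each such block receives weight at least $\delta^{-1/2}F''_B>2C_0$. The closed neighborhood of each weighted vertex has weight at most $2\delta\le1/C_0$.

Let $E_w$ have entry $h(N(w)\cap(B\setminus S))$ at each block $B$, and zero on $\cK$. Its entries are $O(\gamma)$ and their sum is $O(1)$, so $\|\kappa^{1/4}TE_w\|_2\le1$. Apply Lemma \ref{round}, assigning to $w$ the unit vector of $B(w)$ followed by $\kappa^{1/4}TE_w$. We obtain an independent set $Z'$ with error at most $2C_0$. The first coordinates show that $Z'$ meets the required blocks. Since $N(v)$ has weight at most $R_v$, the other coordinates and Lemma \ref{cuts}(ii) give the stated inequality.
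\end{proof}

It remains to represent the set $\cP'$ of unfilled unsaturated blocks. Call $v\in V_{\cP'}$ \textit{usable} if it is alive, has $L_v\le20\varepsilon$, and has no neighbor in $Z'$. For $B\in\cP'$ put
\[
q_B=1+\kappa\gamma+\frac1{20}\sum_{v\in B\setminus S}h_vL_v .
\]

\begin{claim}\label{final}
There are weights $0\le x_v\le h_v$ on the usable vertices with $x(B)=q_B$ for $B\in\cP'$ and $x(K)\le1$ for $K\in\cK$.
\end{claim}

\begin{proof}
Let $I\subseteq\cP'$ and $J\subseteq\cK$. Put $A=I\cup J$, $\Theta=\Theta(A)$, and $X=V_I\setminus V_J$, and let $X'$ be the usable part of $X$. By \eqref{flow}, we must show that $q(I)\le|J|+h(X')$. We may assume $|J|\le q(I)$.

We first bound $\Theta$. Note that $\psi_v\ge1$ when $L_v>20\varepsilon$. By \eqref{expectations} and Claims \ref{outcome} and \ref{saturated},
\begin{align*}
|J|-|I|&\le\kappa\gamma|I|+F'(I)\le O(\sigma(I))+\tau\Theta,\\
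\sz X\le h(X)&\le h(X')+F'(I)+\tau\Theta\le h(X')+O(\sigma(I))+2\tau\Theta .
\end{align*}
Directly from the definitions,
\begin{align*}
\partial(A)&\le|J|-|I|+2s(I)+2\sz X,\\
\kappa\gamma|A|&\le\sigma(I)+(|J|-|I|)_+,\\
a(A)&\le e(I)+2\sz X+\sum_{K\in J}s_K\le e(I)+2\sz X+2s(I)+4\partial(A).
\end{align*}
Thus $\Theta=O(h(X')+\sigma(I)+\tau\Theta)$. As $\tau$ is small, $\Theta=O(h(X')+\sigma(I))$.

The blocks of $I$ are unfilled, so \eqref{capacity} and Claim \ref{saturated} give
\[
y(V_I)\le|J|+\tfrac56h(X')+\sum_{v\in V_I}h_v(\psi_v+R_v)+\tau\Theta .
\]
On the other hand, $F(I)\ge|I|+\delta^2\sigma(I)/2-\tau\Theta$. Substituting the definitions of $F$ and $q$, we obtain
\[
q(I)\le|J|+\tfrac56h(X')-\tfrac12\delta^2\sigma(I)+\kappa\gamma|I|+2\tau\Theta .
\]
Here $\kappa\gamma|I|\le\delta^2\sigma(I)/4$, and $2\tau\Theta\le h(X')/6+\delta^2\sigma(I)/4$. This gives the required inequality.
\end{proof}

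\begin{proof}[Proof of Theorem \ref{main}]
Take $x$ from Claim \ref{final}, and let $H$ be the graph on $\supp x$ formed by the edges of $G$ between different cores. Put $\gamma'=12\gamma/\delta^3$. Then $x(B\cap K)\le\gamma'\le\varepsilon_0$ and $x(N_H(v))\le L_v\le20\varepsilon\le\varepsilon_0$. Since $\kappa\gamma\ge k_0\gamma'$ and $x\le h$, the choice of $q_B$ gives the last hypothesis of Theorem \ref{two}, with $\gamma'$ in place of $\gamma$.

That theorem provides usable representatives for the blocks of $\cP'$. They lie in distinct cores and are independent in $H$, so they are independent in $G$. Add the selected vertices, and one vertex of $Z'$ from each unfilled saturated block. Usable vertices and vertices of $Z'$ are alive, and no usable vertex has a neighbor in $Z'$. The result is an IT of $G$.
\end{proof}

\end{document}
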